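\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\gs}{\boldsymbol{g^s}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Ric}{Ric}
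\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}

\begin{document}
\title[Bernstein's inequality and simplicity]{Bernstein's inequality for simple rings of differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jeffries and Lieberman proved Bernstein's inequality for graded algebras of characteristic zero in which a suitable element has a sandwich Bernstein-Sato polynomial without nonnegative integer roots. That hypothesis forces the ring of differential operators to be simple. We show that simplicity alone is enough, for every finitely generated algebra of characteristic zero, graded or not. A simple ring of differential operators is then finitely generated, Noetherian, and linearly simple. The main step is to prove that on a normal $D$-simple affine variety the algebra of symbols is finitely generated and every nonzero function has a nonzero sandwich Bernstein-Sato polynomial.
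\end{abstract}

\maketitle

\section{Introduction}

Over the last decade, several finiteness theorems for $D$-modules have been carried from smooth varieties to particular classes of singular ones. Let $R$ be a finitely generated commutative algebra of dimension $d$ over a field $K$ of characteristic zero, and let $D_R$ be its ring of $K$-linear differential operators.

\textit{Bernstein's inequality} for $D_R$ is the statement that nonzero modules have Gelfand--Kirillov dimension at least $d$. It fails in general. It was proved for invariants of finite groups in \cite{AHJNTW} and for Segre products of projective spaces in \cite{JL}, and Hsu \cite{Hsu} has a version for Braverman--Kazhdan spaces. Losev \cite{Lo17} proved an analogue for simple modules over filtered algebras. He assumes that the associated graded ring is finitely generated and has finitely many symplectic leaves, each with finite algebraic fundamental group.

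A \textit{sandwich Bernstein-Sato equation} for $g\in R$, as introduced by Jeffries and Lieberman \cite{JL}, is an identity of operators
\[ \sum_i \alpha_i(s)\, g^{s+1}\, \beta_i(s)=b(s)\,g^s, \qquad \alpha_i,\beta_i\in D_R[s],\quad b\in K[s].\]
The monic $b$ of least degree is the \textit{sandwich Bernstein-Sato polynomial} of $g$. Their main result \cite[Theorem~1.1]{JL} gives Bernstein's inequality under three hypotheses: $R$ is graded, a nonzerodivisor $f$ with $R_f$ regular has such a polynomial, and this polynomial has no nonnegative integer root. These hypotheses imply that $D_R$ is a simple ring. We show that nothing more is needed.

\begin{theorem}[Theorem~\ref{thm:simple}]\label{intro:simple}
Let $R$ be any finitely generated algebra of dimension $d$ over a field $K$ of characteristic zero. Suppose that $D_R$ is simple.
\begin{enumerate}
\item The algebra $D_R$ is finitely generated and Noetherian. Its generator filtration $F^\bullet$ is linearly simple, and $\dim_K F^i\asymp i^{2d}$.
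\item Bernstein's inequality holds: there is $c>0$ such that $\dim_K F^i m\geq c\, i^d$ for all $i$ and every nonzero element $m$ of a left or right $D_R$-module.
\item Every nonzerodivisor of $R$ has a nonzero sandwich Bernstein-Sato polynomial.
\item All localizations $R_g$ and local cohomology modules $H^j_I(R)$ have finite length over $D_R$.
\end{enumerate}
\end{theorem}

\textit{Linear simplicity} (Definition~\ref{def:filt}) is the quantitative form of simplicity from which the inequality is deduced in \cite{Bav,AHJNTW,JL}. By part (1), the two conditions are equivalent for $D_R$. Simplicity can be checked \'etale locally, so the theorem applies, for example, to every affine variety with normal toric or generic determinantal singularities (Corollary~\ref{cor:etale}).

Most of the work takes place under a weaker hypothesis. Recall that $R$ is \textit{$D$-simple} if it is a simple $D_R$-module.

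\begin{theorem}[Theorems~\ref{thm:fg}, \ref{thm:symbols}, \ref{thm:SBS} and Proposition~\ref{prop:linear}]\label{intro:normal}
Let $R$ be a normal $D$-simple domain, finitely generated over $K$, and let $X^\circ$ be the smooth locus of $\Spec R$.
\begin{enumerate}
\item For the order filtration, $\gr D_R=\Gamma(T^*X^\circ,\cO)$. This algebra is finitely generated, and its spectrum has symplectic singularities.
\item Every nonzero element of $R$ has a nonzero sandwich Bernstein-Sato polynomial.
\item Every faithful $D_R$-module has dimension at least $\dim R$.
\end{enumerate}
\end{theorem}

The hypothesis holds for direct summands of polynomial rings \cite{Smi}, where ordinary Bernstein-Sato polynomials were constructed in \cite{AMHNB}. The closest predecessors of part (1) are the theorems of Schwarz \cite{Sch} and Fu--Liu \cite{FL} on quotients of $2$-large representations.

Here is an outline of the proof. Let $\omega$ be the symplectic form on $T^*X^\circ$. Consider valuations that are nonnegative on all symbols and centered over the singular locus. In Section~\ref{sec:poles} we show by reduction modulo $p$ that the Poisson bracket has a pole along each of them. Equivalently, $\omega^{d-1}$ is more singular than $\omega^d$ there. In Section~\ref{sec:compare} we use a Monge--Amp\`ere equation to show that the worst pole of $\omega^{d-1}$ is no worse than that of $\omega^d$. Hence $\omega^d$ has no such poles, and finite generation follows from the minimal model program in Section~\ref{sec:fg}. A second reduction modulo $p$ produces the functional equations in Section~\ref{sec:SBS}, and Section~\ref{sec:BI} treats algebras that are not normal.

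We do not settle whether Bernstein's inequality by itself implies that $D_R$ is simple; see Remark~\ref{rem:converse}. The following table locates the recurring notation.

\medskip
\begin{tabular}{lll}
$F^\bullet$ & generator filtration & Definition~\ref{def:filt}\\
$\iota$ & $p$-curvature map & Subsection~\ref{ssec:p}\\
$S$, $\omega$, $\eta$, $\pi$ & symbols and their natural tensors & Subsection~\ref{ssec:W}\\
$W$, $U$, $L$, $E$ & compactification data & Subsection~\ref{ssec:W}\\
$V_k$, $M_k$, $B_k$ & sections, moving and fixed parts & Subsection~\ref{ssec:W}\\
$A$, $\pol$, $\rho$, $|w|$ & invariants of a valuation $w$ & Definition~\ref{def:val}
\end{tabular}

\section{Background}

\subsection{Rings of differential operators}

Differential operators between finitely generated $R$-modules commute with localization and with extension of $K$. Write $[\delta]^j_g$ for the $j$-fold commutator of $\delta$ with $g\in R$. For integers $t\geq\ord\delta$ one has
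\begin{equation}\label{eq:commute}
g^t\delta=\sum_{j=0}^{\ord\delta}(-1)^j\binom tj[\delta]^j_g\,g^{t-j}.
\end{equation}
For a nonzerodivisor $g$, a sandwich equation holds as soon as it holds for infinitely many integers $s\geq0$ \cite[Section~3]{JL}.

\begin{definition}\label{def:filt}
A \textit{generator filtration} of a finitely generated $K$-algebra is given by $F^i=V^i$, where $V$ is a finite-dimensional generating subspace containing $1$. It is \textit{linearly simple} if for some $C$ we have $1\in F^{Ci}\delta F^{Ci}$ whenever $0\neq\delta\in F^i$. Products of subspaces denote linear spans.
\end{definition}

\begin{lemma}\label{lem:field}
It suffices to prove parts (1) and (2) of Theorem~\ref{intro:normal} for $K=\C$.
\end{lemma}
\begin{proof}
The algebraic closure of $K$ in the fraction field of $R$ lies in $R$, and all operators are linear over it. Replacing $K$ by this finite extension, and taking the norm of $b(s)$ at the end, we may assume that $R$ is geometrically integral. Then $\operatorname{End}_{D_R}(R)=K$. By the density theorem $D$-simplicity is preserved by field extensions, and by faithful flatness it descends. The two conclusions also ascend and descend. Now define $R$ and a given element over a finitely generated field, and embed that field in $\C$.
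\end{proof}

\subsection{Reduction to positive characteristic}\label{ssec:p}

A \textit{general reduction} of finitely many complex algebraic data is obtained by defining them over a sufficiently large finitely generated ring $\Lambda\subset\C$ and passing to a geometric closed fiber, over a field $\Bbbk$ of characteristic $p$.

On a smooth $\Bbbk$-variety of dimension $d$, let $\cD$ be the sheaf of crystalline differential operators. The rules $a\mapsto a^p$ for functions and $\partial\mapsto\partial^p-\partial^{[p]}$ for vector fields define a Frobenius-semilinear isomorphism $\iota$ from the functions on the cotangent bundle onto the center of $\cD$. Over its center, $\cD$ is an Azumaya algebra of degree $p^d$ \cite[Theorem~2.2.3]{BMR}.

\subsection{A compactification of the cotangent bundle}\label{ssec:W}

From here through Section~\ref{sec:SBS}, $R$ is a normal finitely generated $\C$-domain of dimension $d\geq1$. Put $X=\Spec R$, let $X^\circ$ be its smooth locus, and let
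\[ S=\Gamma(T^*X^\circ,\cO)=\bigoplus_{k\geq0}S_k \]
be graded by degree along the fibers. By normality, $D_R=\Gamma(X^\circ,\cD)$. Fix $0\neq f\in R$ with $R_f$ regular, and put $\cT=T^*\Spec R_f$. Let $\lambda$ be the Liouville form, $\omega=d\lambda$, and $\pi$ the Poisson bivector. Up to a nonzero constant, the closed form $\eta=\omega^{d-1}$ is the contraction of $\omega^d$ with $\pi$.

Choose a normal projective $\overline X\supset X$ whose boundary supports an effective ample Cartier divisor $X_\infty$. Choose a resolution $Y\to\overline X$ that is an isomorphism over the smooth locus, with an effective divisor $E_0$ such that $-E_0$ is relatively ample and $\operatorname{Supp}E_0$ is the preimage of the singular locus. Let $W$ be the projective completion of the vector bundle $T^*Y$, with hyperplane at infinity $H$. Put $n=\dim W=2d$. We suppress pullbacks of divisors.

Take $N\geq1$ such that $\Omega^1_Y(-(N-1)E_0)$ lies in the image of the pullback of $\Omega^1_{\overline X}$. Take $m_0\gg a\gg0$ such that $G=H+m_0X_\infty-aE_0$ and $G+E_0$ are very ample. We also require that $f$ and a set of generators of $R$ have poles bounded by $m_0X_\infty$. Set
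\[ L=H+m_0X_\infty+NE_0,\qquad E=L-G,\qquad c=\frac1{N+a},\qquad U=W\smallsetminus \operatorname{Supp}E.\]
Constant vector fields extend from affine to projective space, so $\pi$ is regular on $U$.

\begin{lemma}\label{lem:hartogs}
Every section of $kL$ over $U$ extends to $W$ and vanishes along $kE_0$. The same holds, for all $k$, in a general reduction.
\end{lemma}
\begin{proof}
Work over an affine open subset of $\overline X$ on which $X_\infty$ is principal, with coordinate ring generated by $x_1,\dots,x_r$. The section is a sum of symbols $\sigma$ of degrees $j\leq k$ on the smooth locus. By normality, $\sigma(\sum t_i\,dx_i)$ is a polynomial in the $t_i$ with regular coefficients. By the choice of $N$, the poles of $\sigma$ on $Y$ are bounded by $j(N-1)E_0$.
\end{proof}

Let $V_k=H^0(W,kL)$, which is a graded subspace of $S$. On a model where the base ideal of $|kL|$ is principal, write $L=M_k+B_k$, with $kB_k$ the fixed part. Thus $kM_k$ is free and big, and
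\begin{equation}\label{eq:B}
cE\leq B_k\leq(1-c)E.
\end{equation}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. Fix smooth metrics on $L$ and $E$ whose difference has K\"ahler curvature form $\kappa$. Let $\theta_0$ be the curvature of $L$, and let $\ell=-\log|s_E|^2\geq0$, where $s_E$ is the canonical section. Then $\kappa=\theta_0-dd^c\ell$ on $U$. For a basis $(s_i)$ of $V_k$, put $\psi_k=\frac1k\log\sum|s_i|^2$.

\begin{lemma}\label{lem:OT}
There is $k_0$ such that, for $k>k_0$, every $\theta_0$-plurisubharmonic function $\varphi\leq0$ on $W$ satisfies
\[\varphi\leq\psi_k+(k_0/k)\,\ell+C_k,\]
with $C_k$ independent of $\varphi$. In particular, $B_k\leq B_j+(k_0/k)E$ for all $j$.
\end{lemma}
\begin{proof}
We use the global Ohsawa--Takegoshi theorem, as in Demailly approximation \cite{Dem}. It provides $k_0$ and $C$, depending only on $W$ and the metrized bundle $G$, with the following property. At each point $x$ there is a section $s$ of $(k-k_0)L+k_0G$ such that
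\[ |s(x)|^2=e^{(k-k_0)\varphi(x)},\qquad \int_W|s|^2e^{-(k-k_0)\varphi}\kappa^n\leq C.\]
Since $\varphi\leq0$, the sections $s\,s_E^{k_0}$ lie in a bounded subset of $V_k$. Hence
\[k\varphi\leq(k-k_0)\varphi\leq k\psi_k+k_0\ell+O(1).\]
For the last assertion, apply this to $\psi_j-\sup\psi_j$.
\end{proof}

\subsection{Valuations}

\begin{definition}\label{def:val}
A \textit{valuation over $W$} is $w=\ord_F$ for a prime divisor $F$ on a smooth projective model of $W$. For a rational form or polyvector field $\alpha$, let $w(\alpha)$ be its order of vanishing in a \emph{logarithmic} frame along $F$. Put
\[ A(w)=w(\omega^d),\qquad \pol(w)=\max\{0,-w(\pi)\}=\max\{0,A(w)-w(\eta)\}.\]
Regarding elements of $V_k$ as functions, put
\[ \rho_k(w)=\max_{0\neq\sigma\in V_k}\frac{-w(\sigma)}k=w(M_k),\qquad \rho(w)=\sup_k\rho_k(w),\qquad |w|=2\rho_1(w)+w(f).\]
\end{definition}

Since $1,f\in V_1$, we have $0\leq\rho_1\leq\rho_k\leq\rho$ and $w(f)\geq-\rho_1(w)$. Since $d\log a$ is a logarithmic form for any rational function $a$,
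\begin{equation}\label{eq:bracket}
w(\{a,a'\})\geq w(a)+w(a')-\pol(w).
\end{equation}

\begin{lemma}\label{lem:size}
We have $|w|\geq0$, with equality exactly when $w$ is centered in $\cT$. There is $C_1$ such that, for all $w$ and $k>k_0$,
\[ w(E)\leq C_1|w|,\qquad -A(w)\leq C_1|w|,\qquad \rho(w)\leq\rho_k(w)+(k_0C_1/k)|w|.\]
\end{lemma}
\begin{proof}
We have $|w|\geq\rho_1(w)\geq0$. If $|w|=0$, then $w\geq0$ on $V_1$ and $w(f)=0$. So $w$ is centered over $\Spec R_f$. It is not centered on $H$, because $V_1$ generates $L$ on $U$. The converse is clear. Thus $2M_1+\operatorname{div}f$ is an effective divisor whose support is the complement of $\cT$. A multiple of it dominates $E$ and the polar divisor of $\omega^d$, which gives the first two inequalities. The third follows from Lemma~\ref{lem:OT}.
\end{proof}

\section{Poles of the Poisson bracket from one differential operator}\label{sec:poles}

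An operator with $\delta(f)=1$ lowers every valuation that is positive on $f$, but its symbol need not reflect this. In characteristic $p$, its reduced norm does. We first show that $\rho$ cannot increase much under reduction, using Frobenius to generate sheaves as in \cite{Mu}.

\begin{lemma}\label{lem:semicont}
Let $w$ be a valuation over $W$ and $\eps>0$. In a general reduction, the corresponding invariant $\rho_{\Bbbk}(w)$ is at most $\rho(w)+\eps$.
\end{lemma}
\begin{proof}
Write $w=\ord_F$ on a smooth model $W'$, and let $\beta=\inf_kw(B_k)=w(L)-\rho(w)$. Let $H'$ be very ample on $W'$ and put $G'=K_{W'}+(n+1)H'$. As $L$ is big, some $m_1L-G'$ with $m_1>0$ has a nonzero section, say of order $c_1$ along $F$. Hence all sections of $mL+G'$ have order at least $m\beta-c_1$. Fix $m>c_1/\eps$. By generic base change, this bound persists in a general reduction.

In such a reduction, let $s$ be a nonzero section of any $kL$, of order $k\tau$ along $F$. For $q=p^e$, write $qm=jk+r$ with $0\leq r<k$. Multiplication by $s^j$ and the trace of Frobenius give
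\[ \mathrm{Fr}^e_*\cO\big(K_{W'}+rL+q(n+1)H'\big)\longrightarrow\cO(mL+G').\]
For large $e$ the source is $0$-regular with respect to $H'$, by Serre vanishing, so it is globally generated. At the generic point of $F$ the image has order $\lfloor jk\tau/q\rfloor\leq m\tau$. Thus $m\tau\geq m\beta-c_1$, and $\tau\geq\beta-\eps$.
\end{proof}

\begin{proposition}\label{prop:pole}
Suppose that $\delta(f)=1$ for some $\delta\in D_R$. There is $C_0>0$ such that every valuation $w$ over $W$ satisfies
\[ w(f)\leq C_0\big(\rho(w)+\pol(w)\big).\]
\end{proposition}
\begin{proof}
Let $v$ be the order along a prime divisor on a smooth birational model of $X$. Near its generic point choose \'etale coordinates $y_1,\dots,y_d$, where $y_1$ defines the divisor and the others are units. Let $\vartheta_i=y_i\partial/\partial y_i$, with symbol $\zeta_i$. Define
\[ v\Big(\sum c_\alpha\vartheta^\alpha\Big)=\min_\alpha v(c_\alpha)=\tilde v\Big(\sum c_\alpha\zeta^\alpha\Big),\qquad c_\alpha\in\C(X).\]
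Then $\tilde v$ is a valuation over $W$. The first formula defines a valuation on rational operators, because its associated graded ring is an iterated Ore extension of a domain. This is also true for crystalline operators in characteristic $p$. The $\vartheta_i$ do not decrease $v$ on functions, so $\delta(f)=1$ gives $v(f)\leq-v(\delta)$.

Let $C_0$ be a positive integer bounding $\ord\delta$ and the numbers $-v'(\delta)$, where $v'$ runs over the components of $X_\infty$. It does not depend on $v$.

Pass to a general reduction, and write $\Nrd(\delta)=\iota(\sigma)$ with $\sigma$ regular on $T^*X^\circ_\Bbbk$. By Wedderburn's factorization theorem, $\Nrd(\delta)$ is a product of $p^d$ conjugates of $\delta$ in the skew field of $\cD$. So every valuation on this skew field takes on $\Nrd(\delta)$ exactly $p^d$ times its value on $\delta$. Apply this to $-\ord$, to $v$, and to each $v'$. As $\iota(\zeta_i)=\vartheta_i^p-\vartheta_i$, we obtain
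\[ \deg\sigma=p^{d-1}\ord\delta,\qquad \tilde v(\sigma)=p^{d-1}v(\delta),\qquad \tilde v'(\sigma)=p^{d-1}v'(\delta).\]
By the first and third equalities and Lemma~\ref{lem:hartogs}, $\sigma$ is a section of $C_0p^{d-1}L$. The second then gives $-v(\delta)\leq C_0\rho_\Bbbk(\tilde v)$. By Lemma~\ref{lem:semicont},
\begin{equation}\label{eq:vf}
v(f)\leq C_0\,\rho(\tilde v).
\end{equation}

Return to characteristic zero. The restriction of $w$ to $\C(X)$ is either trivial, in which case $w(f)=0$, or equal to $ev$ with $e>0$ and $v$ as above. Let $\sigma=\sum c_\alpha\zeta^\alpha\in V_k$ be homogeneous of degree $j\leq k$. Up to sign, $\alpha!\,c_\alpha y^\alpha$ is obtained from $\sigma$ by $j$ Poisson brackets with the $y_i$. By \eqref{eq:bracket},
\[ e\,v(c_\alpha)\geq w(\sigma)-j\pol(w)\geq-k\big(\rho(w)+\pol(w)\big).\]
Hence $e\rho(\tilde v)\leq\rho(w)+\pol(w)$, and \eqref{eq:vf} finishes the proof.
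\end{proof}

\section{Comparison of the poles of $\omega^{d-1}$ and $\omega^d$}\label{sec:compare}

This section does not use $D$-simplicity. Its goal, Proposition~\ref{prop:compare}, is related to the theorem of Kebekus and Schnell \cite{KS} that top forms control the extension of all forms. Since we do not yet know that $S$ is finitely generated, we have no embedding of $\Spec S$ from which to take a metric. We construct instead K\"ahler metrics in which $\pi$ is almost bounded.

For each $j$, let $W_j\to W$ be a sequence of smooth blowups over $E$ on which $B_j$ is defined. Let $P_j$ be the polar divisor of $\pi$ on $W_j$.

\begin{lemma}\label{lem:polar}
We have $E\cdot M_j^{n-1}\to0$ as $j\to\infty$. There is $b_*>0$ such that, for large $j$ and any choice of $W_j$, each component $F$ of $P_j$ with $F\cdot M_j^{n-1}>0$ satisfies $\ord_FP_j\leq b_*\ord_FE$.
\end{lemma}
\begin{proof}
Fujita approximation gives $M_j^n\to\vol L$. The orthogonality estimate of \cite[Theorem~4.1]{BDPP} gives $(B_j\cdot M_j^{n-1})^2\leq C(\vol L-M_j^n)$ with $C$ independent of $j$. The first assertion follows from \eqref{eq:B}.

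Let $w=\ord_F$ and $\beta=\inf_kw(B_k)$. In this proof, orders of sections are measured in a local frame. General sections $s_0,\dots,s_{n-1}$ of $jL$ have a common order, which is at most $j\beta+k_0w(E)$ by Lemma~\ref{lem:OT}. Their ratios give a transcendence basis of $\C(F)$, because $F\cdot M_j^{n-1}>0$.

Fix $j_0>k_0/c$. Let $s_n$ be the product of $s_E^{j_0}$, a general section of $j_0G$, and a general section of $(j-j_0)L$. Since $\beta\leq(1-c)w(E)$,
\[ w(s_0)<j\beta+j_0c\,w(E)\leq w(s_n)\leq j\beta+(j_0+k_0)w(E).\]
So the forms $\alpha_i=d\log(s_i/s_0)$, for $1\leq i\leq n$, are a logarithmic frame along $F$. Each $s_0s_is_l\,\pi(\alpha_i,\alpha_l)$ is a regular section of $3jL$ on $U$. By Lemma~\ref{lem:hartogs} it has order at least $3j\beta$. Thus $b_*=j_0+3k_0$ works.
\end{proof}

We use the following form of Stokes' theorem twice. If $\Theta$ is a smooth closed positive $(n-1,n-1)$-form, $u$ is smooth, $\chi$ is smooth and nondecreasing, and $\chi(u)$ has compact support, then
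\begin{equation}\label{eq:stokes}
\int\chi(u)\,dd^cu\wedge\Theta=-\int\chi'(u)\,du\wedge d^cu\wedge\Theta\leq0.
\end{equation}
The next proof combines the usual barrier method for degenerate Monge--Amp\`ere equations with an integrated Bochner inequality, in the spirit of \cite{Gue}. A subscript $+$ denotes the positive part of a function or divisor.

\begin{proposition}\label{prop:metric}
Given $\eps>0$ and a sufficiently large $k$, there is a constant $C$ with the following property. For every compact $\Sigma\subset U$ and every $\nu>0$, there is a smooth function $\varphi$ on $U$ such that $\Omega=\theta_0+dd^c\varphi$ is K\"ahler and
\[ |\varphi-\psi_k|\leq\eps\ell+C\ \text{ on }U,\qquad \int_\Sigma\big(|\pi|^2_\Omega-Ce^{\eps\ell}\big)_+\,\kappa^n\leq\nu.\]
\end{proposition}
\begin{proof}
Fix an integer $T\geq2/c$ with $T\kappa\geq\theta_0+\Ric\kappa$. Fix a positive rational number $\eps_1\leq\min\{\frac12,\frac{\eps}{2T+2}\}$, and let $k>k_0/\eps_1$. On $U$, set
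\[ \psi=(1-\eps_1)\psi_k-\eps_1\ell,\qquad \theta=\theta_0+dd^c\psi\geq\eps_1\kappa,\qquad \mu=e^{-T(\psi+\ell)}\kappa^n.\]
Constants denoted $C$ depend only on the data fixed so far. By \eqref{eq:B}, we have $\psi+\ell\geq\frac c2\ell-C$, and hence $\mu\leq Ce^{-\ell}\kappa^n$.

\textbf{Step 1: The metrics.} Let $j$ be a large multiple of $k$, and choose $W_j$ so that $B_k$ is also defined on it. Since $L-E$ is ample on $W$, there is an effective $\Q$-divisor $B'$ supported over $E$ with $M_j-B'$ ample. For a small rational $\tau>0$, put $B=B_j+\tau B'$. Then $M=L-B$ is ample. Choose a metric on $B$ for which $M$ has K\"ahler curvature $\kappa'$.

We use Yau's theorem with degenerate right-hand side \cite[Sections~5--7]{Yau}. Suppose that $\mu'$ is a smooth positive volume form times $|s|^{2a'}$, for a nonzero holomorphic section $s$ and $a'\geq0$. Then $(\kappa'+dd^c\phi)^n=e^\phi\mu'$ has a bounded solution, smooth where $s\neq0$, with $\kappa'+dd^c\phi$ nonnegative and bounded by a multiple of $\kappa'$.

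This applies to $\mu'=|s_B|^2\mu$, whose divisor of zeros is the effective $\Q$-divisor
\[B+T(1-\eps_1)(E-B_k)+K_{W_j/W}.\]
Put $\varphi=\phi+\log|s_B|^2$. It extends to a $\theta_0$-plurisubharmonic function on $W$. On $U$ we have
\begin{equation}\label{eq:MA}
\Omega^n=e^\varphi\mu,\qquad \Ric\Omega=-\Omega+\theta_0+\Ric\kappa+T(\theta-\kappa)\leq T\theta.
\end{equation}

\textbf{Step 2: Bounds on $\varphi$.} We have $\int e^\varphi\mu=M^n\leq\vol L$. Jensen's inequality and the $L^1$-compactness of normalized $\theta_0$-plurisubharmonic functions give $\varphi\leq C$.

The function $\psi$ has logarithmic poles along $(1-\eps_1)B_k+\eps_1E\geq B_j+\eps_1cE$. For small $\tau$, therefore, $\psi-\varphi$ tends to $-\infty$ along $E$ and has a maximum on $U$. There $\Omega\geq\theta\geq\eps_1\kappa$, so $\varphi\geq-C$ at that point by \eqref{eq:MA}. As $\psi$ is bounded above, $\psi-\varphi\leq C$ everywhere. With Lemma~\ref{lem:OT} this gives
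\begin{equation}\label{eq:C0}
\psi-C\leq\varphi\leq\psi+2\eps_1\ell+C,
\end{equation}
and the first required estimate follows.

\textbf{Step 3: The Bochner inequality.} Write $\Delta=\tr_\Omega dd^c$. The mean curvature of $\bigwedge^2T_U$ is the Ricci endomorphism acting as a derivation. By \eqref{eq:MA} its eigenvalues are at most $T\tr_\Omega\theta$. Since $\pi$ is holomorphic, it follows that $\Delta\log(1+|\pi|_\Omega^2)\geq-T\tr_\Omega\theta$. For $b\geq0$, define
\[ u_b=\log(1+|\pi|^2_\Omega)+(T+1)(\psi-\varphi)-\frac{2b}c(\ell+\varphi).\]
Then $\Delta u_b\geq\tr_\Omega\theta-n(T+1+2b/c)$.

At a point where $\Delta u_b<1$, this bounds $\Omega$ below by a positive multiple of $\kappa$. Since $\Omega^n\leq Ce^{-\ell}\kappa^n$, both $\ell$ and $\tr_\kappa\Omega$ are then bounded above, and so is $u_b$. Thus there is a constant $C_b$, independent of $j$ and $\tau$, such that $\Delta u_b\geq1$ wherever $u_b\geq C_b-1$.

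We claim that
\begin{equation}\label{eq:bad}
\int_{\{u_b>C_b\}}\Omega^n\leq n\,(P_j-bE)_+\cdot M^{n-1}.
\end{equation}
Let $h$ be the composite of $u_b$ with a smooth convex function that vanishes below $C_b-1$ and has slope one above $C_b$. Then $\Delta h\geq0$ on $U$, and $\Delta h\geq1$ on $\{u_b>C_b\}$.

Let $P'=(P_j-bE)_++\tau'E$ with $\tau'>0$. Give it a smooth metric, with curvature $\theta'$. For fixed $j$ and $\tau$, the form $\Omega$ is bounded on $W_j$, and $u_b\leq\log(1+|\pi|^2_\Omega)-b\ell+O(1)$. Hence $u=h+\log|s_{P'}|^2$ tends to $-\infty$ along $E$. Apply \eqref{eq:stokes} to $u$ and $\Omega^{n-1}$, with $\chi$ increasing to $1$. This gives
\[ \int_Udd^ch\wedge\Omega^{n-1}\leq\int_U\theta'\wedge\Omega^{n-1}=P'\cdot M^{n-1}.\]
Letting $\tau'\to0$ proves \eqref{eq:bad}.

\textbf{Step 4: Choice of $j$ and $\tau$.} On $\Sigma$, the measure $\Omega^n$ dominates a fixed positive multiple of $\kappa^n$. Also, on $\Sigma$ the inequality $u_b\leq C_b$ implies $|\pi|^2_\Omega\leq C(\Sigma,b)$, with a constant independent of $j$ and $\tau$.

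Choose $b_j$ with $P_j\leq b_jE$. By \eqref{eq:bad}, $u_{b_j}\leq C_{b_j}$ everywhere. By \eqref{eq:C0}, we have $|\pi|^2_\Omega\leq Ce^{\eps\ell}$ off the set in \eqref{eq:bad} with $b=0$. Split that set according to whether $u_{b_*}\leq C_{b_*}$. The integral in the statement is then at most a constant depending on $\Sigma$ times
\[ C(\Sigma,b_*)\;P_j\cdot M^{n-1}+C(\Sigma,b_j)\;(P_j-b_*E)_+\cdot M^{n-1}.\]
Fix $j$ and let $\tau\to0$. By Lemma~\ref{lem:polar}, the second term tends to zero, and the limit of the first is at most $C(\Sigma,b_*)\,b_*\,E\cdot M_j^{n-1}$. This tends to zero as $j\to\infty$. So it suffices to take $j$ large and then $\tau$ small.
\end{proof}

For $m\geq2$, put $\|w\|_m=m\rho(w)+w(f)$. Note that $\|w\|_m\geq|w|$.

\begin{proposition}\label{prop:compare}
Let $t\geq0$. If $A(w)\geq-t\|w\|_m$ for all valuations $w$ over $W$, then $w(\eta)\geq-t\|w\|_m$ for all $w$.
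\end{proposition}
\begin{proof}
Fix a small $\eps>0$. Let $s_L$ be the canonical section of $L$, and define on $\cT$
\[\gamma_k=m(\psi_k-\log|s_L|^2)-\log|f|^2.\]
This is an exhaustion function. Along a boundary divisor with valuation $w$ it grows logarithmically, with coefficient $m\rho_k(w)+w(f)$. By Lemma~\ref{lem:size}, for large $k$ this coefficient lies between $\|w\|_m/(1+\eps)$ and $\|w\|_m$, and $\ell\leq C_1\gamma_k+O(1)$. Put $t'=(1+\eps)(t+\eps)$. On a normal crossings compactification of $\cT$, the hypothesis gives
\[ \int_\cT e^{-t'\gamma_k}\,\omega^d\wedge\bar\omega^d<\infty.\]

The form $\Theta=\eta\wedge\bar\eta$ is closed and positive. For any K\"ahler form $\Omega$, a computation in an orthonormal frame shows that $\Omega^2\wedge\Theta$ is a dimensional constant times $|\pi|^2_\Omega\,\omega^d\wedge\bar\omega^d$. Apply Proposition~\ref{prop:metric} with $\eps/(mC_1)$ in place of $\eps$ and $\Sigma=\{\gamma_k\leq x\}$. Let $\gamma$ be defined like $\gamma_k$, with $\varphi$ in place of $\psi_k$, so that $dd^c\gamma=m\Omega$. For each $x\geq0$ we obtain in this way a smooth plurisubharmonic function $\gamma$ with
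\begin{equation}\label{eq:mass}
|\gamma-\gamma_k|\leq\eps\gamma_k+C,\qquad \int_{\{\gamma_k\leq x\}}(dd^c\gamma)^2\wedge\Theta\leq Ce^{(t'+\eps)x},
\end{equation}
where $C$ does not depend on $x$.

Now fix $w=\ord_F$. If $w$ is centered in $\cT$, then $w(\eta)\geq0$, so assume $|w|>0$. Choose rational functions $z_i=a_i/a_0$, with $a_i\in\cO(\cT)$, that are coordinates at a general point of $F=\{z_1=0\}$. In a small fixed polydisc about this point, consider the shell $\Sigma_r=\{e^{-r}\leq|z_1|^2\leq2e^{-r}\}$ for large $r$. Define on $\cT$
\[ h=(1+2\eps)\|w\|_m\,r+\tau\log\big(|a_0|^2+e^r|a_1|^2+|a_2|^2+\dots+|a_n|^2\big).\]
The logarithm is at most $r+C'\gamma_k+O(1)$ on $\cT$ and at least $-C'r$ on $\Sigma_r$, with $C'$ independent of $r$. Take $x=(1+5\eps)\|w\|_m\,r$ and the corresponding $\gamma$. If $\tau>0$ is small and fixed, then for all large $r$
\[ \Sigma_r\subset\{h>\gamma\}\subset\{\gamma_k\leq x\}.\]

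Apply \eqref{eq:stokes} to $h-\gamma$ and $dd^c(h+\gamma)\wedge\Theta$, with $\chi$ increasing to the indicator function of $(0,\infty)$. This gives the comparison principle
\[ \int_{\{h>\gamma\}}(dd^ch)^2\wedge\Theta\leq\int_{\{h>\gamma\}}(dd^c\gamma)^2\wedge\Theta.\]
On $\Sigma_r$, the form $dd^ch$ dominates a fixed positive multiple of the metric with orthonormal coframe $dz_1/z_1,dz_2,\dots,dz_n$. So the left side is at least a positive constant times $e^{-r\,w(\eta)}$. Using \eqref{eq:mass} and letting $r\to\infty$, we find
\[-w(\eta)\leq(t'+\eps)(1+5\eps)\|w\|_m.\]
Finally, let $\eps\to0$.
\end{proof}

\section{Finite generation from $D$-simplicity}\label{sec:fg}

\begin{theorem}\label{thm:fg}
If $R$ is $D$-simple, then $S$ is finitely generated and $Z=\Spec S$ has canonical Gorenstein singularities. The complement of $T^*X^\circ$ in $Z$ has codimension at least two, and $\omega$ and $\lambda$ extend regularly to a resolution of $Z$.
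\end{theorem}
\begin{proof}
Let $t_m$ be the supremum of $-A(w)/\|w\|_m$ over all $w$ with $|w|>0$. It is finite by Lemma~\ref{lem:size}, and positive since $A(\ord_H)=-d$. By Proposition~\ref{prop:compare},
\begin{equation}\label{eq:both}
A(w)\geq-t_m\|w\|_m\quad\text{and}\quad w(\eta)\geq-t_m\|w\|_m\qquad\text{for all }w.
\end{equation}
Choose $w$ with $|w|>0$ and $-A(w)\geq(t_m-\eps)\|w\|_m$. Then $\pol(w)\leq\eps\|w\|_m$. Also $\rho(w)\leq\|w\|_m/(m-1)$. Lemma~\ref{lem:size} and Proposition~\ref{prop:pole} give
\[ (t_m-\eps)\|w\|_m\leq C_1\big(2\rho(w)+w(f)\big)\leq C_1\Big(\frac{2+C_0}{m-1}+C_0\eps\Big)\|w\|_m.\]
Hence $t_m\leq C_2/(m-1)$, where $C_2=C_1(2+C_0)$.

Letting $m\to\infty$ in \eqref{eq:both}, we see that $A(w)$ and $w(\eta)$ are at least $-C_2\rho(w)$ for every $w$. So $\pol(w)\leq A(w)+C_2\rho(w)$. A second application of Proposition~\ref{prop:pole} yields
\[ w(f)\leq C_0\big(A(w)+(C_2+1)\rho(w)\big).\]
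If $\rho_k(w)=0$, then $|w|=w(f)$, so $\rho(w)\leq(k_0C_1/k)w(f)$. We may therefore fix $k$ such that
\begin{equation}\label{eq:klt}
\rho_k(w)=0\quad\Longrightarrow\quad A(w)>0.
\end{equation}
This includes the case $w(f)=0$, since $w$ is then centered in $\cT$.

Take a smooth model of $W$ on which $M_k$ is defined and in which $T^*X^\circ$ has simple normal crossings complement. Let $W'$ be its part over $X$, and write $W'\smallsetminus T^*X^\circ=\bigcup F_i$ and $w_i=\ord_{F_i}$. On $W'$,
\[ \operatorname{div}(\omega^d)=\sum(A(w_i)-1)F_i,\qquad M_k=\sum\rho_k(w_i)F_i.\]
By \eqref{eq:klt}, there are an integer $q>0$ and a rational $0<\eps<1$ such that every $c_i=A(w_i)+q\rho_k(w_i)-\eps$ is positive. Let $\Delta$ be the sum of $(1-\eps)\sum F_i$ and a general effective divisor $\Q$-linearly equivalent to $qM_k$, with small coefficients. Then $(W',\Delta)$ is klt, $\Delta$ is big over $X$, and $K_{W'}+\Delta\sim_\Q\sum c_iF_i\geq0$.

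Under these conditions the relative log canonical ring is finitely generated \cite[Theorem~1.2]{BCHM}. So $\bigoplus_jH^0(W',jl\sum c_iF_i)$ is a finitely generated $R$-algebra for sufficiently divisible $l$. Since all $c_i>0$, this algebra maps onto $S$.

The variety $Z$ is normal, and $T^*X^\circ$ is the preimage of $X^\circ$ in $Z$. This open set has the same regular functions as $Z$, so its complement contains no divisor. Hence $\omega^d$ trivializes $K_Z$, and $A$ is the log discrepancy of $Z$. It is a positive integer by \eqref{eq:klt}. Thus $Z$ is canonical, and therefore rational and Gorenstein.

On a variety with rational Gorenstein singularities, $2$-forms extend from the smooth locus to a resolution \cite{Nam}; see also \cite{KS}. So $\omega$ extends. On a $\C^*$-equivariant resolution, so does its contraction $\lambda$ with the Euler vector field.
\end{proof}

\begin{theorem}\label{thm:symbols}
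If $R$ is $D$-simple, then $\gr D_R=S$. In particular, $D_R$ is finitely generated and Noetherian.
\end{theorem}
\begin{proof}
Let $\cK$ be the canonical bundle of $X^\circ$, and let $\cD_t$ be the sheaf of twisted differential operators on $\cK^t$, for $t\in\C$. Call a sheaf of twisted differential operators on $X^\circ$ \textit{full} if every homogeneous element of $S$ is the symbol of a global section. We must show that $\cD_0$ is full. We quantize a terminalization, as in \cite{BPW}.

\textbf{Step 1: $\cD_{1/2}$ is full.} Run the minimal model program over $Z$ on an equivariant resolution \cite{BCHM}. This produces a projective crepant morphism $\widetilde Z\to Z$ with $\widetilde Z$ terminal. It is equivariant because $\C^*$ is connected, and it is an isomorphism over the smooth locus of $Z$.

Terminal varieties are smooth in codimension two, and symplectic singularities have only even-dimensional strata \cite{Kal}. So the singular locus of $\widetilde Z$ has codimension at least four. Moreover, $\widetilde Z$ is Cohen--Macaulay and $H^{>0}(\widetilde Z,\cO)=0$. Its smooth locus $Z'$ is therefore a symplectic variety containing $T^*X^\circ$, with
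\[ H^0(Z',\cO)=S,\qquad H^1(Z',\cO)=H^2(Z',\cO)=0.\]

By \cite{BK} and \cite[Sections~2.2--2.3]{Lo12}, a smooth symplectic variety with this vanishing and with a $\C^*$-action scaling the form has a formal quantization $\cQ$ over $\C[[\hbar]]$ that is \textit{graded} and \textit{even}. Graded means that the action lifts to $\cQ$, with $\hbar$ of the same weight as $\omega$, here one. Even means that $\cQ$ has an equivariant anti-automorphism sending $\hbar$ to $-\hbar$ and inducing the identity modulo $\hbar$.

Any graded quantization $\cQ$ of $Z'$ determines twisted differential operators $\cD_\cQ$ on $X^\circ$. Indeed, for affine $O\subset X^\circ$, take the weight $k$ part of $\cQ(T^*O)$ as the operators of order at most $k$, with inclusions given by $\hbar$. Since $\cO(T^*O)$ has no negative weights, the associated graded Poisson algebra is $\cO(T^*O)$. Since $H^1(Z',\cO)=0$, each element of $S_k$ lifts to a weight $k$ section of $\cQ/\hbar^{k+1}$. Hence $\cD_\cQ$ is full.

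Sheaves of twisted differential operators are classified by a complex vector space, on which passage to the opposite algebra acts by $x\mapsto[\cK]-x$ \cite[Section~2]{BB}. If $\cQ$ is even, the class of $\cD_\cQ$ is fixed by this map. So $\cD_\cQ\cong\cD_{1/2}$.

\textbf{Step 2: $\cD_t$ is full for $t\in\frac12+\Z$.} Extend the pullback of $\cK^l$, for $l\in\Z$, to an equivariant line bundle on $Z'$. Choose homogeneous transition functions on an invariant affine cover. Since $H^2(Z',\cO)=0$, they lift order by order to a homogeneous cocycle in $\cQ$. The endomorphisms of the resulting locally free right $\cQ$-module form another graded quantization $\cQ'$. Over $T^*O$, a generator of $\cK^l$ has a unique lift of weight zero. Hence $\cD_{\cQ'}\cong\cK^l\otimes\cD_\cQ\otimes\cK^{-l}\cong\cD_{l+1/2}$, and this sheaf is full by Step~1.

\textbf{Step 3: Interpolation.} Now let $t$ be an indeterminate. The operators of order at most $k$ form a vector bundle $\mathcal E_k$ on $X^\circ\times\mathbb A^1$. Let $\Gamma_k$ be its module of sections, and let $Q_k$ be the cokernel of the symbol map $\Gamma_k\to S_k[t]$. We show by induction that $Q_k=0$.

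By the inductive hypothesis, every global section of order less than $k$ of any $\cD_{t_0}$ lifts to $\Gamma_{k-1}$. Suppose that $\delta\in\Gamma_k$ has symbol $(t-t_0)\sigma$. Subtracting a lift of $\delta|_{t=t_0}$ and dividing by $t-t_0$, we get an operator with symbol $\sigma$. So $Q_k$ is torsion-free over $\C[t]$.

Next, present the finitely generated $R[t]$-module of sections of $\mathcal E_k^\vee$, and dualize. This identifies $\Gamma_k$ with the kernel of a matrix over $R[t]$, and the sections of $\mathcal E_k|_{t=t_0}$ with the kernel of the specialized matrix. For all but finitely many $t_0$, the kernel commutes with specialization. By Step~2, $Q_k=(t-t_0)Q_k$ for infinitely many $t_0$. By generic freeness, $Q_k$ is a torsion $\C[t]$-module. Thus $Q_k=0$, and we set $t=0$.
\end{proof}

\section{Existence of sandwich Bernstein-Sato polynomials}\label{sec:SBS}

We first prove a commutative form of the functional equation. In characteristic $p$ it becomes an identity between central operators. This use of the center is in the spirit of the theory of $p$-supports \cite{Bit}.

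\begin{lemma}\label{lem:classical}
Let $R$ be $D$-simple and $0\neq g\in R$. There are homogeneous $\sigma_i,\sigma_i'\in S$ such that
\[ g\sum_i\sigma_i(\xi)\,\sigma_i'(\xi+d\log g)=1 \]
for all covectors $\xi$ on $X^\circ\smallsetminus\{g=0\}$.
\end{lemma}
\begin{proof}
We must show that $g$ is a unit on the closure in $Z\times Z$ of the set of pairs $(\xi,\xi+d\log g)$. Otherwise there is a map $(\gamma_1,\gamma_2)$ from a smooth curve to this closure, generically landing in the set of pairs, along which $g$ has a zero. Then $\gamma_2^*\lambda-\gamma_1^*\lambda=d\log g$ has a pole. But each $\gamma_i$ lifts to a resolution of $Z$, where $\lambda$ is regular by Theorem~\ref{thm:fg}.
\end{proof}

\begin{theorem}\label{thm:SBS}
If $R$ is $D$-simple, then every nonzero $g\in R$ has a nonzero sandwich Bernstein-Sato polynomial.
\end{theorem}
\begin{proof}
Lift homogeneous generators of $S$ to $D_R$, using Theorem~\ref{thm:symbols}. Their commutators, and the lifts of finitely many defining relations of $S$, are expressed by words of lower order. These identities are defined over a finitely generated ring $\Lambda\subset\C$. So we obtain a form $D_\Lambda$ of $D_R$ whose associated graded ring is a flat, finitely generated form $S_\Lambda$ of $S$.

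In a general reduction, $\Spec S_\Bbbk$ is normal and $T^*X^\circ_\Bbbk$ has complement of codimension at least two in it. Comparing symbols gives
\[D_\Lambda\otimes\Bbbk=\Gamma(X^\circ_\Bbbk,\cD).\]
In particular, this ring contains $\iota(S_\Bbbk)$.

After enlarging $\Lambda$, form the bimodule $P=D_\Lambda[g^{-1}][s]\,\gs$ of \cite[Section~3]{JL}, whose right action is dictated by \eqref{eq:commute}. For $j\in\Z$, let $N_j$ be the $D_\Lambda[s]$-subbimodule generated by $g^j\gs$. Then $P=\bigcup N_j$, and the substitution $s\mapsto s+1$ carries $N_j$ onto $N_{j+1}$.

The quotient $Q=N_0/N_1$ is cyclic over $(D_\Lambda\otimes_\Lambda D_\Lambda^{\mathrm{op}})[s]$. Apply generic freeness to its associated graded module. We obtain $0\neq q(s)\in\Lambda[s]$ such that $Q[q^{-1}]$ is free over $\Lambda[s,q^{-1}]$. After inverting all $q(s+j)$, each $N_j/N_{j+1}$ is free, and hence so is each $P/N_j$. Choose a general reduction in which $q\neq0$. Then every $N_j\otimes\Bbbk(s)$ injects into $P\otimes\Bbbk(s)$.

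For a vector field $\partial$, put $a=\partial(g)/g$. Then $\gs\partial=(\partial-sa)\gs$. Jacobson's formula and the identity $\partial^{[p]}(g)/g=a^p+\partial^{p-1}(a)$ give
\[ \gs\,\iota(\partial)=\big(\iota(\partial)+(s-s^p)a^p\big)\,\gs.\]
Thus the left and right actions of the center differ by translation by $(s-s^p)\,d\log g$ on the Frobenius twist of the cotangent bundle. Rescale $\xi$ in Lemma~\ref{lem:classical} by $(s-s^p)^{-1}$. With $e_i=\deg\sigma_i+\deg\sigma_i'$, we get
\[ \gs=\sum_i(s-s^p)^{-e_i}\;\iota(\sigma_i)\cdot g^p\gs\cdot\iota(\sigma'_i)\]
in $P\otimes\Bbbk(s)$. So $N_0\otimes\Bbbk(s)=N_1\otimes\Bbbk(s)$, and $Q\otimes\Bbbk(s)=0$. Being free, $Q[q^{-1}]$ is zero. Hence $q(s)^l\gs\in N_1$ for some $l$, which is the desired equation.
\end{proof}

By Lemma~\ref{lem:field}, parts (1) and (2) of Theorem~\ref{intro:normal} now hold over any $K$.

\section{Bernstein's inequality from simplicity}\label{sec:BI}

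In this section $K$ is any field of characteristic zero. The next proof uses the functional equation as in \cite[Section~5]{JL}, and ends with the counting argument of \cite{Bav}.

\begin{proposition}\label{prop:linear}
Let $R$ be a normal $D$-simple domain of dimension $d$, and let $F^\bullet$ be a generator filtration of $D_R$. Then $\dim_KF^i\asymp i^{2d}$. There are $0\neq h\in R$ and $C$ such that $h\in F^{Ci}\delta F^{Ci}$ for all $i\geq1$ and $0\neq\delta\in F^i$. Every faithful $D_R$-module has dimension at least $d$.
\end{proposition}
\begin{proof}
Choose a Noether normalization $K[x]=K[x_1,\dots,x_d]\subset R$, and $0\neq f\in R$ such that each $\vartheta_j=f\,\partial/\partial x_j$ preserves $R$. Filter $R$ by degree in a finite generating set. Operators on $R$ lift to the Weyl algebra of a presentation. So an element of $F^i$ has order $O(i)$ and raises degrees by $O(i)$. It is determined by its values on the monomials in $x$ of degree at most its order, whence $\dim F^i=O(i^{2d})$. The linearly independent operators $x^\alpha\vartheta^\beta$ give the lower bound.

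Let $0\neq\delta\in F^i$. Taking $O(i)$ commutators with generators of $R$, we reach a nonzero $r\in R$. Evaluating at $1$ shows that $r$ has degree $O(i)$. Apply the Cayley--Hamilton theorem to $r$, using fixed $K[x]$-module generators of $R$, and cancel powers of $r$. This gives $r'\in R$ and a nonzero polynomial $u=rr'\in K[x]$, both of degree $O(i)$. For any $u\in K[x]$ we have the operator identity
\[ f\,[\vartheta_j,f^{2l}u]-2l\,\vartheta_j(f)\,f^{2l}u=f^{2l+2}\,\partial u/\partial x_j.\]
Using it $O(i)$ times, we find $f^l\in F^{O(i)}\delta F^{O(i)}$ for some $l=O(i)$.

Fix a sandwich equation for $f$ with $b\neq0$, and an integer $l_0\geq0$ larger than all integer roots of $b$. For $l>l_0$, the equation gives $f^{l-1}\in F^{C'}f^lF^{C'}$ with $C'$ independent of $l$. So $h=f^{l_0}$ has the stated property.

A faithful module contains an element $m$ with $hm\neq0$. No nonzero $\delta\in F^i$ can kill $F^{Ci}m$. Thus $F^i$ embeds in $\Hom_K(F^{Ci}m,F^{(C+1)i}m)$, and
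\begin{equation}\label{eq:count}
\big(\dim F^{(C+1)i}m\big)^2\geq\dim F^i.
\end{equation}
The last assertion follows.
\end{proof}

To remove normality we use the Morita context that Smith and Stafford \cite{SS} introduced for curves, and the argument of Montgomery and Small \cite{MS} for finite generation.

\begin{theorem}\label{thm:simple}
Let $R$ be a finitely generated $K$-algebra such that $D=D_R$ is simple. Then conclusions (1)--(4) of Theorem~\ref{intro:simple} hold.
\end{theorem}
\begin{proof}
If $I\neq0$ is a $D$-stable ideal, the annihilator of $R/I$ in $D$ is nonzero. So $R$ is $D$-simple. For an associated prime $\mathfrak p$, the ideal $H^0_{\mathfrak p}(R)$ is nonzero and $D$-stable, so $\mathfrak p$ is nilpotent. Thus the nilradical is the only associated prime.

Let $R'$ be the normalization of $R_{\mathrm{red}}$, and $D'=D_{R'}$. Let $P$ and $Q$ be the spaces of differential operators of $R$-modules $R'\to R$ and $R\to R'$, respectively. Then $PQ\subset D$ and $QP\subset D'$. The natural map $q_0\colon R\to R'$ lies in $Q$.

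Choose a nonzerodivisor $f$ with $(R_{\mathrm{red}})_f$ smooth. The surjection $R_f\to R'_f$ has a $K$-algebra section. This section is a differential operator, since the kernel of the surjection is nilpotent. Multiplying it by a power of $f$ gives an injective $p_0\in P$. If $0\neq r\in R'$, choose $\delta\in D$ with $\delta p_0(r)=1$. Then $q_0\delta p_0(r)=1$. Hence $R'$ is $D$-simple, and the preceding results apply to it.

The ideal $PQ$ of $D$ is nonzero, so $1=\sum_{a=1}^lp_aq_a$ with $p_a\in P$ and $q_a\in Q$. Let $\cA$ be the algebra of $l\times l$ matrices over $D'$, and let $e=(q_ap_b)\in\cA$. Then $e$ is idempotent, and $\delta\mapsto(q_a\delta p_b)$ identifies $D$ with $e\cA e$.

(1) A left $D$-submodule $M$ of $e\cA$ is recovered from the left ideal $\cA M$ as $e\cA M$. So $e\cA$ is a Noetherian left $D$-module, and likewise $\cA e$ is a Noetherian right $D$-module. Hence $D$ is Noetherian. Also $P$ and $Q$, which embed in these two modules, are finitely generated over $D$.

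Let $G^\bullet$ be a generator filtration of $\cA$, and let $y_1=e,y_2,\dots,y_t$ generate $e\cA$ over $D$. Choose a finite-dimensional $V\subset D$ containing all $y_ae$, with $y_aG^1\subset\sum_bVy_b$ for all $a$. Then $eG^ie\subset V^{i+1}$. So $V$ generates $D$, and $F^i=V^i$ satisfies
\[ eG^ie\subset F^{i+1},\qquad F^i\subset G^{O(i)}.\]
Suppose that the entry $e_{ab}$ is nonzero, and let $E_{ba}$ be the matrix unit. As $D'$ is a domain, the map $x\mapsto e(xE_{ba})e$ is injective on $D'$. Hence $\dim F^i\asymp i^{2d}$.

Let $h\in R'$ be as in Proposition~\ref{prop:linear}. The same injection shows that $e\cA h\cA e$ is a nonzero ideal of $D$, so it contains $e$. If $0\neq\delta\in F^i$, apply the proposition to a nonzero entry of $\delta$. This gives $h\in G^{O(i)}\delta G^{O(i)}$, and therefore
\[ e\in(eG^{O(i)}e)\,\delta\,(eG^{O(i)}e)\subset F^{O(i)}\delta F^{O(i)}.\]

(2) By (1), the argument for \eqref{eq:count} applies with $h=1$, and so to every $m\neq0$. It is the same for right modules.

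(3) Let $g$ be a nonzerodivisor. Fix finite generating sets of $P$ and $Q$ over $D$, and let $u$ bound the orders of these generators and of the $p_a$. The identities below are understood for all large integers $s$. By \eqref{eq:commute},
\[ g^s=\sum_{a,b}p_a(q_ag^sp_b)q_b\in P[s]\,g^{s-u}\,Q.\]
Iterating a sandwich equation for the image of $g$ in $R'$ gives $b(s)g^{s-u}\in D'[s]\,g^{s+u+1}D'[s]$ with $b\neq0$. Hence $b(s)g^s$ is a sum of terms $\alpha(s)\,p\,g^{s+u+1}q\,\beta(s)$, where $\alpha,\beta\in D[s]$ and $p,q$ are among the fixed generators. By \eqref{eq:commute} again, $p\,g^{s+u+1}q\in D[s]\,g^{s+1}$.

(4) For suitable $a$ and $b$, the spaces $g^{-ai}R_{\leq bi}$ filter $R_g$ compatibly with $F^\bullet$, and they have dimension $O(i^d)$. By (2), each nonzero subquotient contributes at least $(c+o(1))i^d$ to this dimension. So $R_g$ has finite length. The \v{C}ech complex gives the same for local cohomology.
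\end{proof}

\begin{remark}
If $R$ is graded with $R_0=K$, then $F^1$ lies in some term of any Bernstein filtration. So Theorem~\ref{intro:simple}(2) also gives the inequality for all filtrations compatible with a Bernstein filtration, which is the form stated in \cite[Theorem~1.1]{JL}.
\end{remark}

Since no grading is required, the hypothesis can be verified on local models.

\begin{corollary}\label{cor:etale}
Let $X=\Spec R$ be an irreducible normal complex affine variety. Suppose that each point of $X$ has an \'etale neighborhood that is also \'etale over an affine variety with a simple ring of differential operators. Then the conclusions of Theorem~\ref{intro:simple} hold for $R$. In particular, they hold if $X$ is \'etale locally a normal toric variety or a generic determinantal variety.
\end{corollary}
\begin{proof}
Let $R\to R_1\leftarrow R_2$ be \'etale maps of domains with $D_{R_2}$ simple. A nonzero ideal of $D_{R_1}$ contains a nonzero element of $R_1$, by taking commutators. It then contains a nonzero element of $R_2$, since $R_1$ is algebraic over $R_2$. So $D_{R_1}$ is simple.

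Let $J\neq0$ be an ideal of $D_R$. Modules of principal parts commute with \'etale base change on either side. Hence $D_{R_1}=R_1\otimes_RD_R$, and $R_1\otimes_RJ$ is a nonzero two-sided ideal in it. Thus $R_1\otimes_R(D_R/J)=0$. The neighborhoods cover $X$, so $J=D_R$. Simplicity for the two kinds of models is proved in \cite{Mus} and \cite{LS}.
\end{proof}

\begin{remark}\label{rem:converse}
Simplicity is necessary for Theorem~\ref{intro:simple}(1). For the inequality alone we have only a partial converse. If $R$ is a domain and $I$ is a nonzero proper $D_R$-stable ideal, then $R/I$ has dimension less than $d$. So Bernstein's inequality forces $R$ to be $D$-simple. For normal $D$-simple $R$, Proposition~\ref{prop:linear} shows that it can fail only for modules over $D_R/D_RhD_R$. We do not know whether this quotient, when nonzero, must have a nonzero module of dimension less than $d$.
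\end{remark}

\end{document}
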